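# Distortion in diffeomorphism groups of the circle and the line, in every regularity except $C^2$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G^r$ be $\mathrm{Diff}^r_+(\mathbb S^1)$ or $\mathrm{Diff}^r_c(\mathbb R)$, with $r\in\{1,2,\dots,\infty\}$. An element $f$ is *distorted* in $G^r$ if it lies in a subgroup generated by a finite set $S$ and $\lim |f^k|_S/k=0$. It is *$C^r$-almost reducible* if some sequence of its conjugates, by $C^r$ diffeomorphisms with a common compact support, converges in $C^r$ to an isometry. For $r\ge2$, its *asymptotic variation* is
$$V_\infty(f)=\lim_k \tfrac1k\,\mathrm{Var}(\log Df^k).$$
Both $\|\log Df\|_0$ and $\mathrm{Var}(\log Df)$ are subadditive. Hence a distorted element has no hyperbolic periodic point and, if $r\geq 2$, satisfies $V_\infty(f)=0$.

### Previous results

- Eynard-Bontemps and Militon [EM] proved that, for $f\in G^\infty$ **with a periodic orbit**, distortion, almost reducibility and $V_\infty(f)=0$ are equivalent. They also proved that almost reducibility always implies distortion in $G^\infty$.
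- Eynard-Bontemps and Navas [EN2] obtained versions **with loss of derivatives**. A $C^R$ interval diffeomorphism with $V_\infty=0$ is $C^r$-almost reducible for $r<R/2$, and for $r=R-1$ if $f-\mathrm{id}$ is nowhere $C^R$-flat. For $r\ge3$, a $C^r$-almost reducible element of $\mathrm{Diff}^r_c(\mathbb R)$ is $C^{r-2}$-distorted. They ask whether these losses can be avoided.
- Navas [N1] proved that a $C^1$ diffeomorphism of the circle or a compact interval without hyperbolic periodic points is $C^1$-almost reducible. Whether it is distorted is listed as open in [EM, EN2].
- For smooth circle diffeomorphisms with irrational rotation number, almost reducibility is known for Diophantine rotation numbers [H, Y] and for Baire-generic ones [B]. Avila and Krikorian announced it for all irrational numbers; according to [EN2], their proof is still unpublished.

### Results

**Theorem A.** *Let $f\in G^r$.*

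1. *For $r=1$, $f$ is distorted in $G^1$ if and only if it has no hyperbolic periodic point.*
2. *For $3\le r\le\infty$, $f$ is distorted in $G^r$ if and only if $V_\infty(f)=0$. These conditions hold for every circle diffeomorphism with irrational rotation number.*
3. *For $r\ne2$, if $f$ is $C^r$-almost reducible, then it is distorted in $G^r$.*

There is no periodic orbit hypothesis and no loss of derivatives. In particular, for $2\le r<s\le\infty$, an element of $G^s$ that is distorted in $G^r$ is distorted in $G^s$. This settles a question of Navas [N2] for the circle and the line in this range.

**Theorem B.**

1. *Let $2\le r<\infty$, and let $f$ belong to $G^r$ or $\mathrm{Diff}^r_+([0,1])$. If $f$ has a fixed point and $V_\infty(f)=0$, then $f$ is $C^r$-almost reducible.*
2. *Every $C^\infty$ circle diffeomorphism with irrational rotation number is $C^\infty$-almost reducible.*
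3. *For each $3\le r<\infty$, some $C^r$ circle diffeomorphism with irrational rotation number is not $C^r$-almost reducible.*

B(1) answers the first question on loss of derivatives in [EN2]. B(2) is the statement announced by Avila and Krikorian; we give a proof but claim no priority for the statement. It removes the periodic orbit hypothesis from the whole main theorem of [EM]. B(3) shows that distortion and almost reducibility differ in finite regularity, and answers Question 3 of [EM] negatively on the circle for $r\geq3$.

We do not classify distortion in $G^2$ or in $\mathrm{Diff}^r_+([0,1])$.

We write $\|\cdot\|_s$ for the $C^s$ norm, $R_\alpha(x)=x+\alpha$, and $[a,b]=aba^{-1}b^{-1}$. Constants $C$ may change from line to line.

## 2. Almost reducibility implies distortion

In this section $r\ne2$. By theorems of Mather [M] for $r<\infty$ and Thurston [T] for $r=\infty$, the group $G^r$ is simple, hence perfect. For a compact interval $J$, let $G_J$ be the Polish group of elements of $G^r$ supported in $J$.

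We replace the local perfection theorems used in [A, EM, EN2] by a category argument. We use Pettis' theorem [K, Theorem 9.9]: if a subset $A$ of a Polish group is nonmeagre and has the Baire property, then $AA^{-1}$ is a neighbourhood of the identity. Analytic sets have the Baire property.

**Lemma 2.1.** *Let $J\subset\operatorname{int}J'$. There are a finite set $\Sigma\subset G_{J'}$ and an integer $k$ with the following property. For every identity neighbourhood $V\subset G_{J'}$, each element of $G_J$ close enough to the identity is a product of $k$ factors $[c,v]^{\pm1}$, with $v\in V$ and $c\in V\cup\Sigma$.*

*Proof.* Define $\pi_m:G_{J'}^{2m}\to G_{J'}$ by $\pi_m(p)=[p_1,p_2]\cdots[p_{2m-1},p_{2m}]$. The spaces $P_m=\pi_m^{-1}(G_J)$ are Polish. Their images cover $G_J$, since $\mathrm{Diff}^r_c(\operatorname{int}J')$ is perfect.

There are therefore $m$ and $p\in P_m$ such that every open neighbourhood $O$ of $p$ in $P_m$ has nonmeagre image. Otherwise countably many meagre images would cover $G_J$. By Pettis' theorem, $\pi_m(O)\pi_m(O)^{-1}$ is an identity neighbourhood in $G_J$. So it suffices to decompose $\pi_m(vp)\pi_m(p)^{-1}$ for $v\in G_{J'}^{2m}$ near the identity.

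Let $z_1,\dots,z_{4m}$ be the successive letters $v_i^{\pm1}$ of the word $\pi_m(v)$. Moving the letters $p_i^{\pm1}$ to the right gives
$$\pi_m(vp)\pi_m(p)^{-1}=\prod_i c_iz_ic_i^{-1},$$
where the $c_i$ depend only on $p$. Put $d_i=[c_i,z_i]$ and $y_i=z_1\cdots z_{i-1}$. The product equals
$$\prod_i d_iz_i=\Big(\prod_i[y_i,d_i]\,[c_i,z_i]\Big)\pi_m(v).$$
The elements $y_i,d_i,z_i$ tend to the identity with $v$. Take $\Sigma=\{c_i\}$ and $k=18m$. ∎

Let $H$ denote either $\mathrm{Diff}^r_+(\mathbb S^1)$ or a group $G_J$.

**Proposition 2.2.** *There are identity neighbourhoods $U_n\subset H$ such that, for every sequence $g_n\in U_n$, some finite $S\subset G^r$ satisfies $g_n\in\langle S\rangle$ and $|g_n|_S=O(n)$.*

*Proof.* We use the encoding trick of [CF, A]. A circle diffeomorphism near the identity is a product of two diffeomorphisms near the identity supported in two fixed arcs. So we may assume $H=G_J$.

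Take $J',\Sigma,k$ as in Lemma 2.1. Choose an interval $J''\supset J'$, an element $s\in G_{J''}$ with $sJ'\cap J'=\emptyset$, and $t\in G^r$ such that the intervals $t^nJ''$, $n\ge0$, are disjoint. Choose identity neighbourhoods $V_n\subset G_{J'}$ so small that $F=\prod_n t^nv_nt^{-n}$ converges to a $C^r$ diffeomorphism whenever $v_n\in V_n$. Let $U_n$ be given by Lemma 2.1 for $V_n$.

It suffices to treat one sequence $[c_n,v_n]$, with $v_n\in V_n$ and $c_n\in V_n\cup\Sigma$. The map $F_n=t^{-n}Ft^n$ equals $v_n$ on $J''$. If $c_n\in\Sigma$, then $[c_n,v_n]=[c_n,F_n]$.

Define $F'$ and $F'_n$ in the same way from the sequence $c_n$, replacing terms in $\Sigma$ by the identity. If $c_n\notin\Sigma$, then $[F'_n,s]=c_n\,(sc_n^{-1}s^{-1})$, whose second factor is supported in $sJ'$. Hence $[c_n,v_n]=[[F_n',s],F_n]$. Both expressions have length $O(n)$ in $\Sigma\cup\{s,t,F,F'\}$. ∎

**Corollary 2.3.** *Every countable subset of $H$ lies in a finitely generated subgroup of $G^r$.*

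*Proof.* As in [EM], simplicity shows that each element of $H$ is a product of time-one maps of continuous one-parameter subgroups. If $H=G_J$, these can be taken in $G_{J'}$. Enumerate the countably many time-one maps involved. Choose a root of the $n$-th one in the $n$-th neighbourhood of Proposition 2.2, and apply that proposition. ∎

**Proof of A(3).** Suppose that conjugates of $f$ by elements of $H$ converge to an isometry $R$. Choose $k_n\ge n^2$ with $R^{k_n}\in\operatorname{int}U_n$. Then choose $h_n\in H$ with $g_n=h_nf^{k_n}h_n^{-1}\in U_n$. There is a finite $S$ such that $\langle S\rangle$ contains $f$ and all the $h_n$, and $|g_n|_S=O(n)$. Since $f^{mk_n}=h_n^{-1}g_n^mh_n$ for all $m$,
$$\lim_k |f^k|_S/k\le |g_n|_S/k_n=O(1/n).\qquad∎$$

**Proof of A(1).** Combine A(3) with the theorem of [N1] quoted above. On $\mathbb R$, apply that theorem on an interval containing the support, and extend the conjugacies inside a fixed larger interval. ∎

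## 3. Fixed points: proof of B(1)

Fix $2\le r<\infty$ and $f$ as in B(1). By [EN1, Corollary 2], $V_\infty(f)=0$ implies that $f$ is the time-one map of a $C^1$ vector field $X$ with $DX=0$ at its zeros.

As in [EM], we rescale near fixed points and adjust travel times between them. To avoid losing derivatives, we first accelerate $f$ to a translation, and then remove the irregularity of $X$ gradually, over many fundamental domains.

**Lemma 3.1.** *Fix $A\ge1$, and let $\delta>0$ be small in terms of $A,r$. Let $0\le p<1$ and $g=\mathrm{id}+v$ on $[p,\infty)$, where $v(p)=0$, $v>0$ on $(p,\infty)$, $v=\delta$ on $[1,\infty)$ and $\|v\|_r\le A\delta$. Let $\psi:\mathbb R\to(p,\infty)$ be an increasing $C^2$ diffeomorphism with $\psi(t+1)=g\psi(t)$ and $\psi''/\psi'\to0$ at $-\infty$.*

*Then $\psi$ is $C^r$. Moreover, there is a $C^r$ diffeomorphism $\tilde\psi:\mathbb R\to(p,\infty)$ such that $\tilde\psi=\psi$ near $-\infty$, $|\tilde\psi-\psi|\le1$, $\tilde\psi'=\delta$ wherever $\tilde\psi\ge4$, and*
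$$\|\tilde\psi R_1\tilde\psi^{-1}-\mathrm{id}\|_r\le C(A,r)\,\delta .$$

*Proof.* Put $u=\log\psi'$ and $c=\log Dg$. Then $\|c\|_{r-1}\le C\delta$, $c=0$ on $[1,\infty)$, and $u(t+1)-u(t)=c(\psi(t))$. Consequently
$$u'(t)=\sum_{j\ge1}(c\circ\psi)'(t-j).\tag{1}$$
The variation of $u$ on a unit interval is thus at most $\mathrm{Var}(c)\le C\delta$. So $\psi'(t)\le C(\psi(t+1)-\psi(t))\le C\delta$. It follows that the sum of $\psi'(t-j)$ over those $j$ with $\psi(t-j)\le1$ is at most $C$, and its tails tend to zero locally uniformly.

We claim that $u\in C^s$ and $|u^{(s)}|\le C\delta^s$ for $1\le s\le r-1$. If this holds at lower orders, then $|\psi^{(i)}|\le C\delta^{i-1}\psi'$ for $1\leq i\le s$. The chain rule gives $|(c\circ\psi)^{(s)}|\le C\delta^s\psi'$. Differentiating (1) termwise proves the claim.

After translating $t$, we can write $\psi(t)=\delta t+\delta\omega(t)$ wherever $\psi\ge1$, with $\omega$ of period 1 and mean zero. There $u$ is periodic, so the bound on $u^{(r-1)}$ also controls the lower derivatives and the oscillation of $u$. Hence
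$$\|\omega\|_r\le C\delta^{r-1}.$$

Fix a smooth $\beta$ equal to 1 on $(-\infty,2]$ and to 0 on $[3,\infty)$. Put $\tilde\psi=\psi$ for $\delta t\le3/2$, and $\tilde\psi(t)=\delta t+\delta\beta(\delta t)\omega(t)$ otherwise. In the first range, $\tilde\psi(t+1)=g\tilde\psi(t)$. In the second,
$$\tilde\psi(t+1)-\tilde\psi(t)-\delta=\delta\omega(t)\big(\beta(\delta t+\delta)-\beta(\delta t)\big).$$
This has $C^r$ norm $O(\delta^{r+1})$, while $D^i\tilde\psi^{-1}=O(\delta^{-i})$ for $1\le i\le r$. The estimate follows. ∎

### Collars

A *right collar* of a fixed point $a$, of *width* $5L$ and *speed* $d<L/2$, is an increasing $C^r$ diffeomorphism $h:[a,z]\to[0,5L]$ such that $h_*X=\pm d$ on $[4L,5L]$. Its *error* is the $C^r$ norm of $hfh^{-1}-\mathrm{id}$ on $[0,9L/2]$. Left collars are defined symmetrically.

Let $f_*=\mathrm{id}+w$ be the expression of $f$ or of $f^{-1}$ in a coordinate $y=\lambda(x-a)$. Suppose that $0<y_0<1$ and that a function $v$ on $[0,\infty)$ satisfies
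$$v=w\text{ on }[0,y_0],\quad v>0\text{ on }[y_0,\infty),\quad v=\delta\text{ on }[1,\infty),\quad \|v\|_r\le A\delta.\tag{2}$$
Let $p$ be the last zero of $v$. Let $\psi_f$ be the flow line through $y_0$ of the field $\pm X$ generating $f_*$. Since $DX$ vanishes at zeros of $X$, we have $\psi_f''/\psi_f'\to0$ at $-\infty$.

Let $\psi$ equal $\psi_f$ near $-\infty$ and satisfy $\psi(t+1)=(\mathrm{id}+v)\psi(t)$. Lemma 3.1 applies. In particular $\psi_f$ is $C^r$ near $-\infty$, hence everywhere. Extend $\tilde\psi\psi_f^{-1}$ by the identity on $[0,p]$, multiply it by any $L\le1$, and restrict it to the preimage of $[0,5L]$.

This gives a collar of speed $L\delta$ and error at most $C\delta L^{1-r}$; inversion changes such a bound only by a constant factor. The collar is affine near $a$, with slope $L\lambda$. No fixed point separates its endpoint $z$ from $a+y_0/\lambda$.

Let $\mathcal N$ be the closed set of nonisolated fixed points. By Rolle's theorem, $f-\mathrm{id}$ is $C^r$-flat on $\mathcal N$. We use two kinds of collars.

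**(I) $a$ is an isolated fixed point.** Fix $L$ and a small $\delta$. For large $\lambda$ and the appropriate choice of $f^{\pm1}$, we have $w>0$ on $(0,6]$ and $\|w\|_{C^r[0,6]}\le\delta$. Interpolate from $w$ to $\delta$ on $[1/2,1]$ using a fixed cutoff. This gives (2), with $v\ge w$ on $[0,6]$.

Therefore $\psi_f(t)\le\psi(t)$ whenever $\psi(t)\le6$, so the collar's domain lies in $[a,a+6/\lambda]$. Thus the domain can be made arbitrarily short, with the same width, speed and error bound. Left and right collars with the same parameters fit together at $a$.

**(II) $a\in\mathcal N$ is the left endpoint of a component of the complement of $\mathcal N$.** Take $\lambda=1/L$ and $\delta=\max_\pm\|f_*^{\pm1}-\mathrm{id}\|_{C^r[0,1]}$. Flatness gives $\delta=o(L^{r-1})$ as $L\to0$.

Let $m>0$ be the maximum of $|f_*^{\pm1}-\mathrm{id}|$ over $[0,1/2]$ and both signs. For one choice of $f^{\pm1}$, we have $w(y_1)=m$ at some $y_1\le1/2$. By Taylor's formula, $\ell=(m/\delta)^{1/r}\le y_1$. The interpolation inequality on $[y_1-\ell,y_1]$ gives
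$$|D^jw|\le Cm\ell^{-j}\le C\delta\qquad(0\le j\le r).$$
Hence $w>0$ on $[y_0,y_1]$, where $y_0=y_1-c\ell$ and $c=c(r)\in(0,1)$.

Cut $w$ off to zero between $y_0$ and $y_1$. The result still has $C^r$ norm $O(\delta)$. Add $\delta\gamma(y-y_0)$, where $\gamma$ is a fixed smooth function that vanishes on $(-\infty,0]$, is positive elsewhere, and equals 1 on $[1/2,\infty)$. This gives (2). The resulting collars have slope 1 near $a$, and their width, speed and error tend to zero with $L$.

### Gluing

Suppose that two collars, of speeds $d,d'$, are separated by a gap on which $X\ne0$. Let $T=\int dx/|X|$ be the time needed to cross it. Given $\ell>0$ with $T\ge\ell/\min(d,d')$, there is a smooth positive function $Y$ on an interval of length $\ell$, equal to $d$ and $d'$ near the ends, with
$$\int dy/Y=T,\qquad \|Y\|_r\le C(1+\ell^{-r})(d+d').$$
Indeed, interpolate between $d$ and $d'$, then multiply by $1-s\beta$, where $\beta$ is a bump function equal to 1 on a subinterval and $s\in[0,1)$ is suitably chosen.

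Map the gap onto this interval so that $X$ is sent to $\pm Y$. This joins translates of the two collars in a $C^r$ way, because the flow lines of $X$ are $C^r$. Over the gap and the adjacent constant-speed zones, the conjugate of $f$ is the time-one map of a field satisfying the displayed bound.

Fix $\varepsilon>0$. If $\mathcal N=\emptyset$, there are finitely many fixed points, and we use collars (I) at all of them. First choose widths and target gap lengths adding up to 1. Then take the $\delta$'s small. Finally take the $\lambda$'s so large that all crossing times are large enough. The conjugate is $\varepsilon$-close to the identity.

If $\mathcal N\ne\emptyset$, then $\|f-\mathrm{id}\|_r\le\varepsilon$ outside finitely many components of the complement of $\mathcal N$. Let $(a,b)$ be one of these. Put collars (II) at both ends, with domains $[a,z]$ and $[z',b]$, widths below $(b-a)/8$, and very small speeds and errors.

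- Suppose that no fixed point separates $z$ and $z'$. Replace the collar $h$ at $b$ by $hf^k$, on $[f^{-k}z',b]$. This changes neither its speed nor its error. For a suitable $k\in\mathbb Z$, the domains are disjoint and the crossing time is as large as required. Glue.
- Otherwise, finitely many fixed points lie between $z$ and $z'$. Give the first and last gaps target length $(b-a)/4$. Distribute the remaining length among the other gaps and collars (I) at those fixed points. Then choose their $\delta$'s and $\lambda$'s as above.

At an isolated endpoint of $[0,1]$, use a one-sided collar (I) instead.

We obtain a diffeomorphism of $[a,b]$ that conjugates $f$ to within $\varepsilon$ of the identity. Near each endpoint in $\mathcal N$ it is a power of $f$, so it is $C^r$-tangent to the identity there. Extending these finitely many conjugacies by the identity proves B(1). ∎

## 4. Estimates for irrational rotation numbers

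Let $f$ be a $C^r$ circle diffeomorphism, $r\ge3$, with irrational rotation number $\alpha\in(0,1)$. We use the same letter for its lift. Let $p_n/q_n$ be the convergents of $\alpha$. For $n\ge1$, put
$$\alpha_n=|q_n\alpha-p_n|,\qquad \theta_n=\alpha_{n+1}/\alpha_n,\qquad A_n=(f^{q_n}-p_n)^{(-1)^n},$$
$$m_n(x)=|f^{q_n}(x)-p_n-x|,\qquad M_n=\max m_n=\max(A_n-\mathrm{id}).$$
Then $\mathrm{id}<A_{n+1}<A_n$ and $A_{n+2}^2<A_n$. By Denjoy's theorem, $M_n\to0$. At level $n$ we abbreviate $q=q_{n+1}$ and $\mu=M_n^{1/2}$.

We use the classical description of orbits:

**(P)** The points $f^jx$, $0\le j<q$, cut the circle into the arcs $f^jI$, $0\le j<q-q_n$, and $f^jI'$, $0\le j<q_n$. Here $I$ joins $x$ to $f^{q_n}x=A_n^{\pm1}x$, and $I'$ joins $x$ to $f^{q-q_n}x=(A_nA_{n+1})^{\mp1}x$.

In particular, any $q$ consecutive iterates of $[x,A_nx)$ are disjoint on the circle, and any $q$ consecutive iterates of $[x,A_n^2x]$ cover it.

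Yoccoz [Y] proved the following estimates (see also the survey [EFK]):
$$|D^s\log Df^j(x)|\le C\big(\mu/m_n(x)\big)^s\qquad(1\le s\le r-1,\ 0\le j\le q),\tag{Y1}$$
$$|\log Df^{q_n}|\le C\mu.\tag{Y2}$$

The constants in (Y2), and in (Y1) for $s=1$, depend only on a bound for $\|\log Df\|_2$. We recall why, since B(3) needs this. Bounded distortion gives $Df^i(x)\asymp m_n(f^ix)/m_n(x)$ for $i\le2q$. The chain rule for the Schwarzian derivative $\mathcal S$ then gives $|\mathcal Sf^j|\le CM_n/m_n^2$ for $j\le2q$. At an extremum of $N=D\log Df^j$, we have $N^2=2|\mathcal Sf^j|$. This gives (Y1) for $s=1$ and $j\le2q$ on $[z,A_n^2z]$, where $z$ minimizes $m_n$. The covering property and the chain rule give it everywhere for $j\le q$. Since $Df^{q_n}(z)=1$, (Y2) follows on the same interval. It spreads by the identity $Df^{q_n}(f^iy)/Df^{q_n}(y)=Df^i(f^{q_n}y)/Df^i(y)$.

By (Y2) and $A_{n+2}^2<A_n$,
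$$M_{n+2}\le\tfrac23M_n\quad\text{for large }n.\tag{3}$$

For a base point $x$, put $\chi(t)=x+(A_nx-x)t$, $a=\chi^{-1}A_n\chi$ and $b=\chi^{-1}A_{n+1}\chi$. On any fixed compact interval, (Y2) gives $m_n\circ\chi\asymp A_nx-x$ when $\mu$ is small. So (Y1) and (Y2) give, on that interval,
$$a=R_1+O(\mu),\qquad b=R_{b(0)}+O(\mu),\qquad D^{s+1}a,\ D^{s+1}b=O(\mu^s)\tag{4}$$
for $1\le s\le r-1$. The first two estimates hold in $C^r$, and $0<b(0)<1$. We have used that these bounds are preserved by inversion.

Yoccoz proved the next inequality with exponent $(r-1)/2$ in place of $r-2$. We need the exponent $r-2$.

**Lemma 4.1.** *For $3\le r<\infty$,*
$$M_{n+1}\le CM_n(\theta_n+M_n^{r-2}),$$
*where $C$ depends only on $r$ and a bound for $\|\log Df\|_{r-1}$.*

*Proof.* We may assume that $M=M_n$ is small. Take $x$ with $m_{n+1}(x)=M_{n+1}$, and work on a fixed compact interval of $t$. Call a function *$\epsilon$-polynomial* if it is uniformly within $O(\epsilon)$ of a polynomial whose degree is bounded in terms of $r$ only.

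For $0\le j\le q$, put
$$F_j=f^j\chi,\qquad \lambda_j=DF_j(0),\qquad H_j=(F_j-F_j(0))/\lambda_j,\qquad N_j=D\log DF_j.$$
By (Y1), $N_j=O(\mu)$. Hence $\lambda_j\asymp|f^j[x,A_nx]|$, so $\lambda_j\le CM$ and $\sum_{j<q}\lambda_j^2\le CM$.

We show by induction on $i\le r-2$ that all $DH_j$ are $M^i$-polynomial. For $i=0$ this is just boundedness. Assume it for some $i\le r-3$. Since $\mathcal Sf$ is $C^i$, Taylor's formula shows that
$$\mathcal SF_j=\sum_{l<j}\lambda_l^2\,\mathcal Sf\big(F_l(0)+\lambda_lH_l\big)\,(DH_l)^2$$
is $M^{i+1}$-polynomial. It is also $O(M)$. Now $N_j$ is a fixed point of
$$N\longmapsto N_j(0)+\int_0^t\big(\mathcal SF_j+N^2/2\big).$$
On functions of size $O(\mu)$, this operator has Lipschitz constant $O(\mu)$. Iterating it $2i+2$ times from zero shows that $N_j$ is $M^{i+1}$-polynomial. The same then holds for $DH_j=\exp\int_0^tN_j$, by truncating the exponential series. This completes the induction.

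It follows that $v=m_{n+1}\circ\chi/(A_nx-x)$ is $M^{r-2}$-polynomial, with degree at most some $d=d(r)$. The interval $[x,A_nx]$ contains $\lfloor1/\theta_n\rfloor$ consecutive fundamental domains of $A_{n+1}$. Thus $v(t_0)\le2\theta_n$ for some $t_0\in[0,1]$.

By commutation and (Y2), $v=O(\theta_n)$ at the points $a^i(t_0)$, $0\le i\le d$. These points lie in $[0,d+2]$ and are at least $1/2$ apart. Lagrange interpolation gives $v(0)\le C(\theta_n+M^{r-2})$. ∎

## 5. Distortion for irrational rotation numbers

**Proposition 5.1.** *For $3\le r<\infty$, every $f\in\mathrm{Diff}^r_+(\mathbb S^1)$ with irrational rotation number is distorted.*

*Proof.* Take $n$ large and $x$ with $A_nx-x=M_n$. Put $N=\lceil(\log M_n)^2\rceil$.

*A large power that is small in the chart $\chi$.* By Dirichlet's principle, there are $m\in\{N,2N,\dots,N^2\}$ and an integer $0\le i\le m$ with $|mb(0)-i|\le1/N$. Order the commuting factors of $e=a^{-i}b^m$ so that the partial sums of their translation parts stay in $[-2,2]$. By (4),
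$$\|e-\mathrm{id}\|_{C^r[-4,4]}=O(1/N+N^2\mu)\longrightarrow0 .$$
On the circle, $E=A_n^{-i}A_{n+1}^m$ equals $f^{\pm k}$, where $k=iq_n+mq\ge Nq$.

*Decomposition of $E$.* Multiplying $e-\mathrm{id}$ by a fixed cutoff gives a diffeomorphism $w$ supported in $Z=\chi[-1/4,1/4]$ and equal to $E$ near $x$. The arcs $f^jZ$, $0\le j<q$, are disjoint. Put $W=\prod_{j<q}f^jwf^{-j}$.

Since $E$ commutes with $f$, the map $W^{-1}E$ is the identity near each $f^jx$, $0\leq j<q$. Let $w'$ and $w''$ be its restrictions to the arcs $I$ and $I'$ of (P), extended by the identity. Each arc of (P) meets only the two arcs $f^lZ$ containing its endpoints. So the restriction of $W^{-1}E$ to an arc $f^jI$ of (P) is the $f^j$-conjugate of $w'$, and likewise for $f^jI'$ and $w''$. Using $\prod_{j<l}f^jwf^{-j}=(wf)^lf^{-l}$, we obtain
$$E=(wf)^qf^{-q}\,(w'f)^{q-q_n}f^{-(q-q_n)}\,(w''f)^{q_n}f^{-q_n}.\tag{5}$$

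The maps $w,w',w''$ are supported in $\chi[-3,3]$. In the chart $\chi$, they tend to the identity in $C^r$. Indeed, near $I$ and $I'$, the map $W$ is made of $w$ and its conjugates by $A_n^{\pm1}$ and $(A_nA_{n+1})^{\mp1}$, and (4) applies.

*Word length.* Let $J=[0,1/2]$. Fix two smooth circle diffeomorphisms equal on $J$ to $y/2$ and to $y/2+1/8$. Together with $R_{1/4}$, they realize on $J$ every map $y\mapsto2^{-d}y+2^{-d-2}l$, $l\in\mathbb Z$, by a word of length at most $d+3$. Hence some word $z$ of length $O(|\log M_n|)$ is affine on $J$, with $zJ\supset\chi[-3,3]$ and $|zJ|\le CM_n$.

The elements $z^{-1}wz$, $z^{-1}w'z$ and $z^{-1}w''z$ tend to the identity in $G_J$. Choose a subsequence of levels such that the $l$-th triple lies in $U_{3l}\cap U_{3l+1}\cap U_{3l+2}$, and $|\log M_n|\ge l$ at that level. Proposition 2.2 gives a finite set $S\ni f$ in which $w,w',w''$ have length $O(|\log M_n|)$ along this subsequence. By (5),
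$$\frac{|f^k|_S}{k}\le\frac{Cq\,|\log M_n|}{Nq}\longrightarrow0.\qquad∎$$

## 6. Charts and models

In this section all maps are smooth. A *level $n$ chart* for $f$, with *$C^s$ error* $\eta$, is an increasing diffeomorphism $\kappa$ of $\mathbb R$ such that
$$\kappa^{-1}A_n\kappa=R_1,\qquad\|\kappa^{-1}A_{n+1}\kappa-R_{\theta_n}\|_s\le\eta .$$

**Lemma 6.1.** *For all $s,N$, there are level $n$ charts with $C^s$ error $O(\mu^N)$ as $n\to\infty$.*

*Proof.* Here $O(\cdot)$ refers to every fixed $C^s$ norm on every fixed compact interval. Consider the class of sequences of maps that are within $O(\mu)$ of bounded translations, and within $O(\mu^N)$ of polynomials of bounded degree. It is closed under composition. By (4) and Taylor's formula, it contains $a$ and $b$.

Suppose that $a=R_1+P+O(\mu^N)$, where $P=O(\mu^i)$ is a polynomial and $1\le i<N$. Solve $Q(t+1)-Q(t)=-P(t)$ with a polynomial $Q=O(\mu^i)$. The local inverse of $k=\mathrm{id}+Q$ is in the class, as one sees by iterating $y\mapsto t-Q(y)$ a total of $N$ times. Moreover $kak^{-1}=R_1+O(\mu^{i+1})$.

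After finitely many such changes, we have a local coordinate $\tilde\chi$ in which $a=R_1+O(\mu^N)$ and $b=\mathrm{id}+P+O(\mu^N)$, with $P$ a bounded polynomial of bounded degree. The relation $ab=ba$ gives $P(t+1)-P(t)=O(\mu^N)$. Hence $P$ is a constant $c$, up to $O(\mu^N)$.

Choose $k_0=\mathrm{id}+O(\mu^N)$ on $[0,1]$, equal to $t$ near 0 and to $a(t-1)$ near 1. Put $\kappa=\tilde\chi k_0$ on $[0,1]$, and extend it by $\kappa(t+1)=A_n\kappa(t)$. Then $\kappa^{-1}A_{n+1}\kappa$ commutes with $R_1$ and equals $R_c+O(\mu^N)$. Its translation number is $\theta_n$, so $c=\theta_n+O(\mu^N)$. ∎

The next lemma distributes the error of a chart over a prescribed set of orbit intervals. It is a localized version of Herman's averaging [H].

**Lemma 6.2.** *Let $s\geq1$, and let $\kappa$ be a level $n$ chart for $f$ with $C^s$ error $\eta\le\eta_0(s)$. Let $P\subset\{0,\dots,q-1\}$ be nonempty. There is a circle diffeomorphism $\Psi$ with the following properties, where $C=C(s)$.*

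1. *For $0\le j<q$, we have $\Psi f^j\kappa(t)=j\alpha+\alpha_nk_j(t)$, with $\|k_j-\mathrm{id}\|_{C^s[-7,7]}\le C\eta$.*
2. *We have $\Psi f\Psi^{-1}=uR_\alpha$, with $u$ supported in $\bigcup_{j\in P}(j\alpha+\alpha_n[-5,5])$. In each coordinate $t\mapsto j\alpha+\alpha_nt$, $j\in P$, the map $u$ is $C\eta/|P|$-close to the identity in $C^s[-6,6]$.*

*Proof.* For $\gamma=f^iR_l$, with $i,l\in\mathbb Z$, put $\deg\gamma=i$ and $\rho(\gamma)=i\alpha+l$. These maps form a group with basis $A_n,A_{n+1}$.

Suppose that $\gamma=A_n^kA_{n+1}^m$ satisfies $|\deg\gamma|\le2q$, and that $\kappa^{-1}\gamma\kappa$ moves some point by at most 20. Then $|kq_n/q-m|\le2$ and $|k+m\theta_n|\le21$, so $|k|,|m|\le23$. Thus there are boundedly many such $\gamma$, and each satisfies
$$\kappa^{-1}\gamma\kappa=\mathrm{id}+\rho(\gamma)/\alpha_n+O(\eta)\quad\text{in }C^s.\tag{6}$$

Fix a smooth $\beta\ge0$, supported in $[-3,3]$ and equal to 1 on $[0,2]$. For $0\le i\le q$, define
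$$\Psi_i(x)=\frac{\sum_\gamma\beta(\kappa^{-1}\gamma^{-1}x)\,\big(\alpha_n\kappa^{-1}\gamma^{-1}x+\rho(\gamma)\big)}{\sum_\gamma\beta(\kappa^{-1}\gamma^{-1}x)},$$
where both sums run over $i\le\deg\gamma<i+q$. By (P), the denominator is at least 1. Reindexing gives $\Psi_iR_1=R_1\Psi_i$ and $\Psi_{i+1}f=R_\alpha\Psi_i$.

For $x=f^j\kappa(t)$, with $|t|\le7$ and $0\leq j<q$, only boundedly many terms contribute, and (6) applies to each $\gamma^{-1}f^j$. So every $\Psi_i$ satisfies property 1. Therefore so do
$$\Psi=\frac1{|P|}\sum_{i\in P}\Psi_i,\qquad \hat\Psi=\frac1{|P|}\sum_{i\in P}\Psi_{i+1}.$$
These charts cover the circle, so $\Psi$ and $\hat\Psi$ are diffeomorphisms. Also $\Psi f\Psi^{-1}=uR_\alpha$, with $u=\Psi\hat\Psi^{-1}$.

On the circle, $\Psi_i-\Psi_{i+1}$ is supported in
$$f^i\kappa[-3,3]\cup f^{i+q}\kappa[-3,3]\subset f^i\kappa[-4,4].$$
With property 1, this gives the support of $u$. By the count above, only boundedly many of these differences are nonzero on a given $f^j\kappa[-7,7]$. Hence $(\Psi-\hat\Psi)\circ f^j\kappa=O(\alpha_n\eta/|P|)$ in $C^s[-7,7]$, which proves property 2. ∎

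Fix a finite $r\ge3$. Let $0\in P\subset\{0,\dots,q_{n+1}-1\}$ and $0<\ell\le1\le K$. A circle diffeomorphism $\varphi$ is an *$(n,P,\ell,K)$-model* if, for each $j\in P$, the map $\xi_j(t)=\varphi(j\alpha+\alpha_nt)$ satisfies
$$D\xi_j\ge\ell/K,\qquad\|D\xi_j\|_r\le K\ell\qquad\text{on }[-6,6].$$
Write $F_\varphi=\varphi R_\alpha\varphi^{-1}$.

**Lemma 6.3.** *There are positive constants $C,\eta_0,\sigma_0$, depending only on $r$, with the following properties. Let $\varphi$ be an $(n,P,\ell,K)$-model with $\|F_\varphi-R_\alpha\|_r\le1$.*

*(a) If $f$ has a level $n$ chart with $C^r$ error $\eta\le\eta_0$, then a smooth conjugate of $f$ is within $CK^{3r}\ell^{1-r}\eta/|P|$ of $F_\varphi$ in $C^r$.*

*(b) If $\theta_n\le\sigma\le\sigma_0$, there is an $(n+1,P',\sigma\ell,CK)$-model $\varphi\Psi$ such that*
$$|P'|\ge\frac{|P|}{8\sigma},\qquad\|\Psi-\mathrm{id}\|_0\le2\alpha_n,\qquad\|F_{\varphi\Psi}-F_\varphi\|_r\le CK^{3r}\ell^{1-r}\frac{\sigma}{|P|}.$$

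*Proof.* (a) By Lemma 6.2, $\varphi\Psi$ conjugates $f$ to $(\varphi u\varphi^{-1})F_\varphi$. Let $\bar u$ be $u$ in the $j$-th coordinate. On $[-5,5]$, the function
$$\xi_j\bar u-\xi_j=(\bar u-\mathrm{id})\int_0^1D\xi_j\big(\mathrm{id}+\tau(\bar u-\mathrm{id})\big)\,d\tau$$
has $C^r$ norm at most $CK\ell\eta/|P|$. Also $|D^i\xi_j^{-1}|\le CK^{3i-2}\ell^{-i}$ for $1\le i\le r$. The chain rule gives the required bound for $\varphi u\varphi^{-1}-\mathrm{id}$. Composing with $F_\varphi$ costs a constant factor.

(b) Fix a 1-periodic bump function $0\le\beta\le1$ that vanishes on $[-1/4,1/4]$ and equals 1 on some interval. Choose $\tau\in[0,1)$ so that the field $Y=\sigma(1-\tau\beta)$ satisfies $\int_0^1dy/Y=1/\theta_n$. Let $Y^t$ be its flow, and put $\zeta(y)=Y^{y/\theta_n}(0)$.

Then $\zeta$ fixes 0 and commutes with $R_1$. Moreover $\zeta R_{\theta_n}\zeta^{-1}=Y^1$, and $\zeta(\theta_nt)=\sigma t$ for $|\sigma t|\le1/4$. So $\kappa=\alpha_n\zeta^{-1}$ is a level $n$ chart **for the rotation $R_\alpha$**, with $C^{r+1}$ error $O(\sigma)$.

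Apply Lemma 6.2 to this chart, with $s=r+1$. The proof of (a) gives the bound on $F_{\varphi\Psi}-F_\varphi$. Property 1 gives $\|\Psi-\mathrm{id}\|_0\le2\alpha_n$, and
$$\varphi\Psi(j\alpha+\alpha_{n+1}t)=\xi_j\big(k_j(\sigma t)\big)\qquad(j\in P,\ |\sigma t|\le1/4).\tag{7}$$
Let $P'=\{j+mq:\ j\in P,\ 0\le m\le1/(8\sigma)\}$. Its elements are less than $q_{n+2}=\lfloor1/\theta_n\rfloor q+q_n$. Since $mq\alpha\equiv\pm m\alpha_{n+1}$ modulo 1, formula (7) gives the model bounds at every index in $P'$. ∎

## 7. End of the proofs

Both constructions below use successive conjugations, in the manner of Anosov and Katok.

### Proof of B(2)

Fix a finite $r\ge3$, put $p=3r+4$, and take $n_0$ large. Define
$$K_{n_0}=1/\alpha_{n_0},\qquad K_{n+1}=\min(K_n/\theta_n,\ K_n^p).$$
We construct $(n,\{0\},1,K_n)$-models $\varphi_n$, starting from $\varphi_{n_0}=\mathrm{id}$.

If $K_{n+1}=K_n/\theta_n$, take $\varphi_{n+1}=\varphi_n$. Otherwise $\theta_n\le\sigma:=K_n^{-3r-2}$, and we apply Lemma 6.3(b). The new model has the required bounds, because $CK_n/\sigma\le K_n^p$. It changes $F_{\varphi_n}$ by at most $CK_n^{-2}\le1/K_n$ in $C^r$. The sequence $K_n$ increases, and at least doubles at each step of this second kind. Hence, throughout the construction,
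$$\|F_{\varphi_n}-R_\alpha\|_r\le2\alpha_{n_0}.\tag{8}$$

We claim that $K_n$ is bounded by a fixed power of $1/M_n(f)$. Put $L_n=\log(1/M_n(f))$. Apply Lemma 4.1 in regularity $2p+2$. There are $c>0$ and $n_1\geq n_0$ such that, for each $n\ge n_1$,
$$\log(1/\theta_n)\le L_{n+1}-L_n+c\qquad\text{or}\qquad L_{n+1}\ge2pL_n .$$
By (3), we can choose $\Lambda\ge1$ such that $cn\le\Lambda L_n$ for all $n\ge n_1$, and such that
$$\log K_n\le\Lambda L_n+cn\tag{9}$$
holds at $n=n_1$.

Inequality (9) passes from $n$ to $n+1$. In the first case, use $K_{n+1}\le K_n/\theta_n$ and $L_{n+1}\ge L_n$. In the second, use $\log K_{n+1}\le2p\Lambda L_n\le\Lambda L_{n+1}$. Thus $K_n\le M_n^{-2\Lambda}$ for $n\geq n_1$.

Lemma 6.1 provides charts for $f$ with $C^r$ error $O(M_n^{6r\Lambda+1})$. By Lemma 6.3(a), $f$ has a smooth conjugate within $O(M_n)$ of $F_{\varphi_n}$. By (8), for large $n$ this conjugate is within $3\alpha_{n_0}$ of $R_\alpha$ in $C^r$. Since $r$ and $n_0$ are arbitrarily large, $f$ is $C^\infty$-almost reducible. ∎

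### Proof of A(2)

Distortion implies $V_\infty(f)=0$, as noted in the introduction.

If $f$ has irrational rotation number, it is distorted. This follows from Proposition 5.1 for finite $r$, and from B(2) and A(3) for $r=\infty$.

Otherwise some power $f^k$ has a fixed point, and $V_\infty(f)=0$ implies $V_\infty(f^k)=0$. Then $f^k$ is almost reducible, by B(1) for finite $r$ and by [EM] for $r=\infty$. By A(3), $f^k$ is distorted, and hence so is $f$. ∎

### Proof of B(3)

We construct $f$ for which $M_n(f)$ decays more slowly than is possible for any diffeomorphism of rotation number $\alpha$ near $R_\alpha$.

*Construction.* Let $C\geq1$ be the constant of Lemma 6.3, and let $\Lambda$ be large in terms of $r$. Put
$$\ell_1=\tfrac12,\qquad\sigma_n=\Lambda^{-n}\ell_n^{r-2},\qquad\ell_{n+1}=\sigma_n\ell_n,\qquad K_n=2C^{n-1}.$$
Since $r-1\ge2$, we have $\log(1/\ell_n)=O((r-1)^n)$. Choose $\alpha$ with its first two partial quotients equal to 1, and the others so large that
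$$\theta_n\le\min\big(\sigma_n,\exp(-r^n)\big)\qquad(n\ge1).$$

Since $1/3<\alpha_1<1/2$, the identity is a $(1,\{0\},\ell_1,K_1)$-model. Repeated application of Lemma 6.3(b) gives $(n,P_n,\ell_n,K_n)$-models $\varphi_n$, with $\varphi_{n+1}=\varphi_n\Psi_n$ and $|P_n|\ell_n\ge8^{-n}$. For $\Lambda$ large,
$$\|F_{\varphi_{n+1}}-F_{\varphi_n}\|_r\le CK_n^{3r}8^n\Lambda^{-n}\le4^{-n}.$$
So the hypothesis of that lemma persists, and $F_{\varphi_n}$ converges in $C^r$ to a diffeomorphism $f$ with rotation number $\alpha$.

For $m>n$, the map $\Psi_n\cdots\Psi_{m-1}$ moves points by at most $2\sum_{i\ge n}\alpha_i\le3\alpha_n$. Therefore
$$\varphi_m[-4\alpha_n,4\alpha_n]\supset\varphi_n[-\alpha_n,\alpha_n].$$
The left side has length at most $8M_n(F_{\varphi_m})$, and the right side has length at least $2\ell_n/K_n$. Letting $m\to\infty$, we obtain, for some $c>0$,
$$M_n(f)\ge\frac{\ell_n}{4K_n}\ge\exp\big(-c(r-1)^n\big).\tag{10}$$

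*Obstruction.* Let $C_1$ be a constant for which Lemma 4.1 holds for all $g$ with rotation number $\alpha$ and $\|g-R_\alpha\|_r\le1/2$. Choose $\epsilon>0$ with $2C_1\epsilon^{r-2}\le1$, and put
$$y_n=\epsilon\exp\big(-2c(r-1)^n\big).$$
By the choice of $\alpha$, there is $n_1$ such that $\alpha_n<y_n$ and $\theta_n\le y_n^{r-2}$ for all $n\ge n_1$.

Suppose that $g=hfh^{-1}$ is sufficiently $C^r$-close to $R_\alpha$. Then $M_{n_1}(g)\le y_{n_1}$. By Lemma 4.1 and induction,
$$M_{n+1}(g)\le2C_1y_n^{r-1}\le y_{n+1}\qquad(n\ge n_1).$$
But $M_n(f)\le\|Dh^{-1}\|_0\,M_n(g)$, which contradicts (10) for large $n$.

So the conjugates of $f$ do not accumulate on $R_\alpha$ in $C^r$. By continuity of the rotation number, they accumulate on no other rotation. ∎
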